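\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{step}{Step}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\mR}{\mathbb{R}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\pr}{pr}
\let\<\langle
\let\>\rangle

\begin{document}

\title{Corrugations and the Smallest Dirac Eigenvalue}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a compact connected spin manifold of dimension $n$. For $n\geq 6$ we
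construct an open set of conformal classes on $M$ in which every non-zero Dirac
eigenvalue of every metric, normalized by the volume, exceeds in absolute value
the smallest eigenvalue of the round sphere. Thus the theorem of Aubin and
Schoen has no analogue for the Dirac operator. For all $n\geq 3$ we obtain the
same bound up to an arbitrarily small error. This determines the spinorial
$\tau$-invariant: it equals that of the sphere, unless the index theorem forces
it to vanish.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $M$ is a compact connected spin manifold without boundary, of
dimension $n\geq 3$. The Dirac operator of a metric $g$ is denoted by $D^g$.
A metric is called \emph{$D$-minimal} if $\dim\ker D^g$ equals the lower bound
given by the index $\alpha(M)\in KO_n$. Ammann, Dahl and Humbert \cite{adh}
proved that $D$-minimal metrics exist on every such $M$. In particular
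$\alpha(M)$ is the only obstruction to a metric for which $D^g$ is invertible.

Invertibility is a conformally invariant property, and it has a conformally
invariant measure. Let $\mu^+(g)$ and $-\mu^-(g)$ be the positive and the
negative eigenvalue of $D^g$ closest to zero, and set
$$
\lambda^\pm_{\min}(g)=\inf_{\tilde g\in[g]}\mu^\pm(\tilde g)\vol(M,\tilde g)^{1/n},
\qquad
\lambda(g)=\min\{\lambda^+_{\min}(g),\lambda^-_{\min}(g)\}.
$$
These \emph{B\"ar--Hijazi--Lott invariants} are positive \cite{lott,ammann03}.
By Hijazi's inequality \cite{hijazi} their value on the round sphere is
$\lambda_n=\frac n2\omega_n^{1/n}$, where $\omega_n=\vol(S^n)$. For every metric
one has \cite{ammann03,aghm}
\begin{equation}\label{aubin}
\lambda^\pm_{\min}(g)\leq\lambda_n .
\end{equation}

The analogy with the Yamabe problem raises two questions. The first is whether
$\lambda(g)<\lambda_n$ for all conformal classes other than that of the round
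sphere. For the Yamabe constant this is the theorem of Aubin and Schoen
\cite{aubin,schoen}. Ammann \cite{ammann09} showed that strict inequality yields
a minimizing solution of the spinorial Yamabe equation
\begin{equation}\label{sye}
D^g\psi=\pm|\psi|^{\frac2{n-1}}\psi .
\end{equation}
Strict inequality is known when $g$ is conformally flat near a point where the
mass endomorphism is non-zero \cite{ahm,adhh}. See \cite{isobe,isx} for
perturbations of the sphere and \cite{weixu} for recent work on compactness of
solutions.

The second question is how large $\lambda^\pm_{\min}$ can be on a given manifold.
The \emph{$\tau$-invariant} $\tau^\pm(M)$ is the supremum of
$\lambda^\pm_{\min}(g)$ over all $g$ with $D^g$ invertible, and is $0$ if there
is no such $g$. Ammann and Humbert computed it for surfaces \cite{ah}. In higher
dimensions the best general result is the surgery formula of \cite{adhtau}. It
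gives a constant $\Lambda_n>0$ below which $\min\{\tau^+,\tau^-\}$ is a spin
bordism invariant, and it is asked there whether $0<\tau^+(M)<\Lambda_n$ can
occur.

We answer both questions. The answer to the first one is negative on every
manifold of dimension at least $6$.

\begin{theorem}\label{main_exact}
Let $M$ be a compact connected spin manifold of dimension $n\geq 6$. There is a
non-empty $C^2$-open set of $D$-minimal metrics $g$ on $M$ such that
$$
|\mu|\vol(M,\tilde g)^{1/n}>\frac n2\,\omega_n^{1/n}
$$
for every $\tilde g\in[g]$ and every non-zero eigenvalue $\mu$ of $D^{\tilde g}$.
For these metrics the Weyl tensor vanishes nowhere, and \eqref{sye} has no
non-zero solution with $\int_M|\psi|^{2n/(n-1)}\,dv^g\leq\lambda_n^n$.
\end{theorem}

Thus equality holds in \eqref{aubin} for both signs, and the infimum is not
attained. We know of no earlier example in dimension $\geq3$, apart from the
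round sphere, with $\lambda(g)=\lambda_n$. Even the local part of the
Aubin--Schoen theorem, for metrics which are not conformally flat in dimension
$\geq6$, does not carry over. (Such a statement was announced in a version of the
preprint \cite{sirexu}; see Remark~\ref{rem.sign} for a check of the decisive
sign.) We do not exclude solutions of \eqref{sye} of higher energy, and we leave
the first question open for $n=3,4,5$.

The proof of Theorem~\ref{main_exact} starts from the following result, which
holds in all dimensions.

\begin{theorem}\label{main_approx}
Let $M$ be a compact connected spin manifold of dimension $n\geq 3$. For every
$\epsilon>0$ there is a $D$-minimal metric $g$ on $M$ with
$\lambda(g)>\lambda_n-\epsilon$.
\end{theorem}

Together with \eqref{aubin} and the index theorem this settles the second
question.

\begin{corollary}
For $M$ as in Theorem~\ref{main_approx},
$$
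\tau^+(M)=\tau^-(M)=
\begin{cases}
\frac n2\,\omega_n^{1/n}, &\text{if $\alpha(M)=0$;}\\
0, &\text{if $\alpha(M)\neq0$.}
\end{cases}
$$
If $\alpha(M)=0$ and $n\geq6$, the supremum is attained.
\end{corollary}

In place of surgery we use corrugations, in the spirit of Nash and Gromov
\cite{nash,gromov}. We let the metric oscillate rapidly with a small amplitude
$\eta$. On large scales the Dirac operator is unchanged, while the volume element
shrinks by a factor $1-c\eta^2$. This is an elementary case of Serre's inequality
for divergence-free positive tensors \cite{serre}. On the scale of the
oscillation there is a loss of at most $C\eta$. When the construction is repeated
the gains accumulate and the losses do not, which proves
Theorem~\ref{main_approx}.

For Theorem~\ref{main_exact} the loss has to be removed altogether. We expand the
energy of a concentrating solution to second order in the metric, as is done for
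the Yamabe equation in \cite{brendle} and for perturbations of the sphere in
\cite{isobe,isx}. The second order term is the sum of a positive term and of a
term which vanishes when there are enough reflection symmetries. We then build
metrics which have these symmetries, approximately, near every point.

\section{Preliminaries}

\subsection{The nonlinear Dirac equation}

We set
$$
p=\frac{2n}{n-1},\qquad q=\frac{2n}{n+1},\qquad F(\psi)=|\psi|^{p-2}\psi,\qquad
E_n=\lambda_n^n .
$$
By $\<\cdot,\cdot\>$ we mean the real part of the Hermitian product, and
$\|\cdot\|_s$ is the $L^s$-norm. The Euclidean metric is $\delta$, and $B(R)$ is
the ball of radius $R$ about $0\in\mR^n$. For locally bounded sequences, weak
convergence means weak-$*$ convergence in $L^\infty$ on compact sets.

A \emph{weight} is a measurable function $w:M\to[\frac12,1]$. A \emph{solution
for $(g,w)$} is a non-zero spinor $\psi\in W^{1,2n}$ with
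$D^g\psi=\pm wF(\psi)$. Its \emph{energy} is $\int w|\psi|^p\,dv^g$. We omit $w$
if $w=1$. Replacing Clifford multiplication by its negative reverses the sign in
the equation, so we always take the sign $+$ when we study a sequence of
solutions. Solutions are then critical points of
$$
I_{g,w}(\psi)=\int\Big(\frac12\<D^g\psi,\psi\>-\frac wp|\psi|^p\Big)\,dv^g ,
$$
and the critical value is $\frac1{2n}$ times the energy. The quantities
$I_{g,w}(\psi)$, $\|\psi\|_p$ and $\|D^g\psi\|_q$ are unchanged when $(g,\psi)$
is replaced by $(f^2g,f^{-\frac{n-1}2}\psi)$.

\begin{theorem}[Ammann \cite{ammann03,ammann09}]\label{thm.ammann}
The number $\lambda(g)$ is positive, and it is the largest constant such that
\begin{equation}\label{sobolev}
\lambda(g)\Big|\int\<D^g\psi,\psi\>\,dv^g\Big|\leq\|D^g\psi\|_q^2
\end{equation}
for all $\psi\in W^{1,q}$. If $\lambda(g)<\lambda_n$, there is a solution for $g$
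of energy $\lambda(g)^n$.
\end{theorem}

Inserting a solution for $(g,w)$ into \eqref{sobolev}, we see that its energy $E$
satisfies
\begin{equation}\label{energybound}
E\geq\lambda(g)^n(\sup w)^{1-n}.
\end{equation}
The image of $D^g$ in $L^q$ is the annihilator of $\ker D^g$. Polarization of
\eqref{sobolev} and duality therefore give
\begin{equation}\label{distance}
\dist_{L^p}(\psi,\ker D^g)\leq2\lambda(g)^{-1}\|D^g\psi\|_q .
\end{equation}

\subsection{Dirac operators for different metrics}\label{sec.metrics}

Let $a$ be a positive $g$-symmetric endomorphism field and put
$v_a=(\det a)^{1/(n-1)}$. Let $g_a$ be the metric for which $v_a^{-1}ae_i$ is an
orthonormal frame whenever $e_i$ is $g$-orthonormal. Every metric has this form
for a unique $a$, and $dv^{g_a}=v_a\,dv^g$. We identify the spinor bundles of $g$
and $g_a$ by means of these frames, following Bourguignon and Gauduchon
\cite{bg}. Then $D_a:=v_aD^{g_a}$ is symmetric with respect to $dv^g$, and
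\begin{equation}\label{Da}
\begin{gathered}
D_a\psi=\sum_ie_i\cdot\nabla^g_{ae_i}\psi+\tfrac12(\dv a)\cdot\psi+\Omega_a\cdot\psi,\\
\Omega_a=\frac14\sum_{i,j,k}\big\<a^{-1}(\nabla^g_{ae_i}a)e_j,e_k\big\>\,
e_i\wedge e_j\wedge e_k .
\end{gathered}
\end{equation}
Indeed, in an orthonormal frame $\tilde e_i$ the zero order part of a Dirac
operator is the sum of a vector and of the $3$-form
$\frac18\sum\<[\tilde e_i,\tilde e_j],\tilde e_k\>\,e_i\wedge e_j\wedge e_k$. This
gives $\Omega_a$. The vector acts skew-symmetrically, so it is determined by the
symmetry of $D_a$.

As $\nabla a$ is symmetric, $a^{-1}$ may be replaced by $a^{-1}-1$ in $\Omega_a$.
Hence $|\Omega_a|\leq C|a-1||\nabla a|$ for $a$ near $1$, and the quadratic part
of $\Omega_{1+h}$ is
$$
\Omega(h)=-\frac14\sum_{i,j,k}\<h(\nabla_{e_i}h)e_j,e_k\>\,e_i\wedge e_j\wedge e_k .
$$
Let $T_\psi$ be the symmetric part of $(X,X')\mapsto\<X\cdot\nabla_{X'}\psi,\psi\>$.
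Expanding the determinant we get, for $a=1+h$ near $1$,
\begin{equation}\label{expandI}
\begin{split}
I_{g_a}(\psi)=I_g(\psi)+\int\Big(&\frac12\big\<h,T_\psi-\tfrac1n|\psi|^pg\big\>
+\frac1{4n}|h|^2|\psi|^p+\frac12\<\Omega_a\cdot\psi,\psi\>\\
&+O\big((\tr h)^2+|h|^3\big)|\psi|^p\Big)\,dv^g .
\end{split}
\end{equation}

Suppose that $g$ and $a$ are diagonal in the same coordinates. In the normalized
coordinate frame the Christoffel symbols $\Gamma$ with three distinct indices
vanish. It follows that
\begin{equation}\label{diagonal}
\Omega_a=0,\qquad(\dv a)_j=e_j(a_{jj})+(\text{terms bilinear in $\Gamma$ and $a-1$}).
\end{equation}
For diagonal $a$ and $a'$ we also have $(\delta_a)_{a'}=\delta_{aa'}$.

\subsection{Solutions on Euclidean space}

For a unit spinor $\xi$ let
$$
\Psi_\xi(y)=n^{\frac{n-1}2}(1+|y|^2)^{-\frac n2}(1-y)\cdot\xi .
$$
The spinors $t^{-\frac{n-1}2}\Psi_\xi((y-x)/t)$ are called \emph{bubbles}. They
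form a manifold parametrized by $(x,t,\xi)$. A bubble $\Psi$ solves
$D\Psi=F(\Psi)$, has energy $E_n$, and satisfies
\begin{equation}\label{critical}
T_\Psi=\tfrac1n|\Psi|^p\,\delta .
\end{equation}
We pass freely between $\mR^n$ and the round sphere by stereographic projection.
An equation $D\psi=\phi$ on $\mR^n$ with $\psi\in L^p$ and $\phi\in L^q$ holds on
all of $S^n$, since the singularity at infinity is removable
\cite[Section~3]{adhtau}. On the sphere $\Psi_\xi$ is a Killing spinor,
$\nabla_X\Psi_\xi=-\frac12X\cdot\Psi_\xi$, with $|\Psi_\xi|^{p-2}=n/2$.

\begin{theorem}[Borrelli, Malchiodi and Wu \cite{bmw}]\label{thm.bmw}
Every weak solution of $D\psi=F(\psi)$ on $S^n$ with $\int|\psi|^p=E_n$ is a
bubble.
\end{theorem}

The next lemma is due to Isobe \cite{isobe}. We include a short proof.

\begin{lemma}\label{lem.kernel}
The kernel of $L=D-F'(\Psi_\xi)$ in $L^p$ is the tangent space at $\Psi_\xi$ of
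the manifold of bubbles.
\end{lemma}

\begin{proof}
Work on $S^n$, and put $\Psi_0=\Psi_\xi/|\Psi_\xi|$ and $u=\<\phi,\Psi_0\>$. The
equation $L\phi=0$ reads $D\phi=\frac n2\phi+\frac n{n-1}u\Psi_0$. The Killing
equation and the Schr\"odinger--Lichnerowicz formula give
$$
\Delta u=\<D^2\phi-D\phi,\Psi_0\>-\tfrac{n(n-2)}4u=nu .
$$
So $u$ lies in a space of dimension $n+1$. If $u=0$, then $\phi$ is a Killing
spinor orthogonal to $\Psi_0$. Thus $\dim\ker L$ is at most the dimension of the
manifold of bubbles, whose tangent space it contains.
\end{proof}

\begin{lemma}\label{lem.blowup}
There are $\beta_0,C>0$, depending only on $n$, with the following property. Let
$P_k=\sum e_i\cdot\partial_{a_ke_i}+V_k$ be operators and $u_k\geq\frac14$
functions on balls exhausting $\mR^n$. Suppose that, locally uniformly,
$$
|a_k-1|\leq\beta+o(1),\qquad V_k=o(1),\qquad u_k\leq1+\beta+o(1)
$$
with $\beta\leq\beta_0$. Let $\psi_k\in W^{1,2n}_{\rm loc}$ satisfy
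$P_k\psi_k=u_kF(\psi_k)$ and $\int_Ku_k|\psi_k|^p\leq E+o(1)$ for each compact
$K$. Assume that $|\psi_k(0)|$ and $\sup|\psi_k|$ tend to $n^{\frac{n-1}2}$. Then
$E\geq(1-C\beta)E_n$. If $\beta=0$ and $E=E_n$, then along a subsequence $\psi_k$
tends locally uniformly to some $\Psi_\xi$, and $u_k$ tends weakly to~$1$.
\end{lemma}

\begin{proof}
For compactly supported $\phi$ and $s\in\{q,2n\}$ we have the
Calder\'on--Zygmund inequality $\|\partial\phi\|_s\leq C\|D\phi\|_s$. If $\beta_0$
is small, the $P_k$ therefore satisfy uniform interior $W^{1,s}$-estimates. Along
a subsequence $\psi_k\to\psi\neq0$ locally uniformly and $u_k\to u$ weakly. Put
$e=\int u|\psi|^p\in(0,E]$.

Let $\zeta$ be a cut-off function with $\zeta=1$ on $B(R)$, support in $B(2R)$ and
$|d\zeta|\leq2/R$. By H\"older's inequality $\|d\zeta\cdot\psi\|_q\to0$ as
$R\to\infty$. Up to errors which vanish when first $k$ and then $R$ tend to
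infinity, $\phi=\zeta\psi_k$ satisfies
$$
\int\<P_k\phi,\phi\>=e,\qquad\|P_k\phi\|_q\leq(1+\beta)e^{1/q},\qquad
\|(P_k-D)\phi\|_q\leq C\beta e^{1/q},
$$
and $\|\phi\|_p\leq Ce^{1/p}$. Now \eqref{sobolev} for the round sphere gives
$\lambda_n(1-C\beta)e\leq(1+C\beta)e^{2/q}$. As $2/q=1+1/n$, this is the first
claim.

If $\beta=0$, then $D\psi=uF(\psi)$ with $u\leq1$, so that
$\lambda_ne\leq(\int u^q|\psi|^p)^{2/q}\leq e^{2/q}$. For $e\leq E_n$ this forces
$e=E_n$, and $u=1$ almost everywhere on $\{\psi\neq0\}$. By
Theorem~\ref{thm.bmw} the spinor $\psi$ is a bubble. In particular it has no
zeros, and the normalization shows that $\psi=\Psi_\xi$.
\end{proof}

\subsection{Sequences of solutions}

Let $g$ be $D$-minimal, let $g_k=g_{a_k}$, and let $w_k$, $w$ be weights. We say
that $(g_k,w_k)$ \emph{tends weakly to $(g,w)$} if
$$
a_k\to1,\qquad\dv a_k\to0,\qquad\Omega_{a_k}\to0,\qquad w_kv_{a_k}\to w
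$$
weak-$*$ in $L^\infty$, and if the \emph{amplitude}
$\beta=\limsup\|a_k-1\|_\infty$ is below a small constant depending only on $n$.
For example, this holds with $\beta=0$ if $g_k\to g$ in $C^1$ and $w_k\to w$
weakly.

Given solutions $\psi_k$ for $(g_k,w_k)$, we let $x_k$ be a maximum point of
$|\psi_k|$ and define $t_k$ by $|\psi_k(x_k)|=(n/t_k)^{\frac{n-1}2}$. The sequence
\emph{concentrates} if $t_k\to0$. The following alternative is of the kind used
in \cite{adhtau}.

\begin{lemma}\label{lem.sequence}
Let $(g_k,w_k)$ tend weakly to $(g,w)$ with amplitude $\beta$.
\begin{enumerate}[\rm(i)]
\item For large $k$ the metric $g_k$ is $D$-minimal, $\lambda(g_k)$ is bounded
away from $0$, and all $\kappa\in\ker D^{g_k}$ satisfy
$\|\kappa\|_\infty\leq C\|\kappa\|_p$ with $C$ independent of $k$.
\item If solutions $\psi_k$ for $(g_k,w_k)$ are uniformly bounded, a subsequence
converges uniformly to a solution for $(g,w)$, and the energies converge.
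\item If they concentrate, the lower limit of their energies is at least
$(1-C\beta)E_n$, where $C$ depends only on $n$. If in addition $\beta=0$ and the
energies are at most $E_n$, then $y\mapsto w_k(\exp^g_{x_k}t_ky)$ tends weakly to
$1$ along a subsequence.
\end{enumerate}
\end{lemma}

\begin{proof}
Localizing the Calder\'on--Zygmund inequality gives
$\|\nabla\phi\|_s\leq C_n\|D^g\phi\|_s+C_g\|\phi\|_s$ for $s\in\{q,2n\}$, where
$C_n$ depends only on $n$. As $\beta$ is small, \eqref{Da} yields
\begin{equation}\label{elliptic}
\|\phi\|_{W^{1,s}}\leq C\big(\|D_{a_k}\phi\|_s+\|\phi\|_s\big)
\end{equation}
for large $k$. Moreover $D_{a_k}\phi\to D^g\phi$ weakly for smooth $\phi$. By
symmetry of $D_{a_k}$ it follows that $D_{a_k}\phi_k\to D^g\phi$ as distributions
whenever $\phi_k\to\phi$ in $L^1$.

We claim that $\|\phi\|_{W^{1,q}}\leq C\|D_{a_k}\phi\|_q$ for large $k$ and all
$\phi\perp\ker D^g$. Otherwise \eqref{elliptic} and Rellich's theorem produce a
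non-zero element of $\ker D^g$ which is orthogonal to $\ker D^g$. The claim gives
$\dim\ker D_{a_k}\leq\dim\ker D^g$, and equality holds as $g$ is $D$-minimal. So
$\ker D_{a_k}$ is a complement of $(\ker D^g)^\perp$. The claim and the embedding
$W^{1,q}\subset L^p$ now give \eqref{sobolev} for $g_k$ with a uniform constant.
The bound for $\kappa$ follows from \eqref{elliptic} with $s=2n$ and
interpolation. This proves (i).

In (ii) the $\psi_k$ are bounded in $W^{1,2n}$, so we can pass to the limit. The
limit is non-zero by (i) and \eqref{energybound}. For (iii) apply
Lemma~\ref{lem.blowup} to $t_k^{\frac{n-1}2}\psi_k(\exp^g_{x_k}t_ky)$.
\end{proof}

\section{Proof of Theorem \ref{main_approx}}

\subsection{Corrugated metrics}\label{sec.corr}

Let $g$ be $D$-minimal. Let $h_*$ be a homogeneous quadratic polynomial on
$\mR^n$ with values in the trace-free diagonal matrices. In this section $h_*=0$
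suffices, and another choice will be made in Section~\ref{sec.final}.

For small $r>0$ choose a maximal $10r$-separated set $X_r\subset M$, and normal
coordinates $x$ about each of its points. The coordinate balls $B(5r)$ are
disjoint. With a cut-off function of $|x|/r$ we interpolate between
$\delta_{1+h_*}$ on the balls $B(4r)$ and $g$ outside the balls $B(5r)$. Call the
result $g_r'$. Both metrics are $\delta+O(|x|^2)$, so that
\begin{equation}\label{scaled}
|(\nabla^g)^j(g_r'-g)|\leq Cr^{2-j},\qquad j=0,\dots,3.
\end{equation}
In what follows $g_r$ is any family of metrics which tends to $g$ in $C^1$ and
equals $\delta_{1+h_*}$ on the balls $B(3r)$, for instance $g_r=g_r'$. It is
$D$-minimal for small $r$ by Lemma~\ref{lem.sequence}.

Let $\chi:M\to[0,1]$ be smooth, equal to $1$ on the balls $B(r)$ and supported in
the balls $B(2r)$, and put $\rho=\chi^4$. Let $H(\theta)$ be the diagonal matrix
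with
$$
H_{11}=0,\qquad H_{jj}(\theta)=\cos\Big(\theta+\frac{2\pi j}{n-1}\Big),\quad j=2,\dots,n.
$$
It is trace-free and has mean value zero. If $n\geq4$, then $|H|^2=(n-1)/2$. For
small $\eta>0$ and large $N$ we define
$$
g_{r,N}=\delta_{1+u},\qquad u=h_*+\eta\rho H(Nx_1),
$$
on the balls $B(3r)$, and $g_{r,N}=g_r$ elsewhere.

\begin{lemma}\label{lem.corr}
There are $\eta_0,c,C>0$, depending only on $n$, such that the following holds
for $\eta\leq\eta_0$ and small $r$. As $N\to\infty$, the pair $(g_{r,N},1)$ tends
weakly to a pair $(g_r,w_r)$, with amplitude at most $C\eta$, and
$w_r\leq1-c\eta^2\rho^2$. Every weak limit of $w_r$ as $r\to0$ is at most
$1-c\eta^2$.
\end{lemma}

\begin{proof}
We have $g_{r,N}=(g_r)_a$ with $a=1+\eta\rho(1+h_*)^{-1}H(Nx_1)$. By
\eqref{diagonal} the form $\Omega_a$ vanishes. Since $H_{11}=0$, no derivative of
$H$ occurs in $\dv a$. So $a-1$ and $\dv a$ are linear in $H(Nx_1)$, with smooth
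coefficients independent of $N$. Hence they tend weakly to $0$.

The weak limit $w_r$ of $v_a$ is its mean value over $\theta=Nx_1$. As $a_{11}=1$,
the number $v_a$ is the geometric mean of $a_{22},\dots,a_{nn}$. If $\bar a$ is
their arithmetic mean, then
$$
v_a\leq\bar a-c\sum_{j\geq2}(a_{jj}-\bar a)^2 .
$$
The mean value of $\bar a$ over $\theta$ is $1$. That of the sum is at least
$c\eta^2\rho^2$, because $H$ is trace-free and $h_*$ is small. Finally, the balls
$B(10r)$ cover $M$. As $r\to0$ the set $\{\rho=1\}$ thus fills at least the
fraction $10^{-n}-o(1)$ of any fixed ball. This gives the last claim, after
decreasing $c$.
\end{proof}

\subsection{Iteration}

\begin{proof}[Proof of Theorem \ref{main_approx}]
Fix $\eta\leq\eta_0$ and a $D$-minimal metric $g$. Apply
Lemma~\ref{lem.sequence}, with amplitude $0$, to $(g_r,w_r)$ along sequences
$r\to0$. By \eqref{energybound} and Lemma~\ref{lem.corr}, every solution for
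$(g_r,w_r)$ has energy at least
$$
\min\big\{E_n,\ (1-c\eta^2)^{1-n}\lambda(g)^n\big\}-o(1).
$$
Fix a small $r$ and apply Lemma~\ref{lem.sequence} again, now to $g_{r,N}$ with
$N\to\infty$. Using Theorem~\ref{thm.ammann} we find that for large $N$ the metric
$g_{r,N}$ is $D$-minimal and
$$
\lambda(g_{r,N})^n\geq\min\big\{(1-C\eta)E_n,\ (1+c\eta^2)\lambda(g)^n\big\}.
$$
The constants $c$ and $C$ do not depend on $g$. By \cite{adh} there is a
$D$-minimal metric to start from, and its invariant $\lambda$ is positive. After
finitely many repetitions we reach a $D$-minimal metric with
$\lambda^n\geq(1-C\eta)E_n$. Since $\eta$ can be arbitrarily small, the theorem
follows.
\end{proof}

\section{Solutions concentrating at a point}

From now on $n\geq6$. On $\mR^n$ we write $Y=1+|y|$. Bubbles near $\Psi_\xi$
satisfy $|\Psi|+Y|\partial\Psi|\leq CY^{1-n}$. The assumption on $n$ means that
$Y^{5-2n}\in L^1$ and $Y^{2-n}\in L^q$.

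\subsection{The second variation}

Let $h$ be a smooth trace-free symmetric endomorphism field on $\mR^n$ with
\begin{equation}\label{growth}
|h|+Y|\dv h|\leq CY^2,\qquad|\Omega(h)|\leq CY^3 .
\end{equation}
For $\Psi=\Psi_\xi$ put
$\cR(h)=\sum e_i\cdot\partial_{he_i}\Psi+\frac12(\dv h)\cdot\Psi\in L^q$, and
\begin{equation}\label{defQ}
\cQ(h,\xi)=\int\Big(\frac1{4n}|h|^2|\Psi|^p+\frac12\<\Omega(h)\cdot\Psi,\Psi\>
-\frac12\<\cR(h),L^{-1}\cR(h)\>\Big)\,dy .
\end{equation}
Here $L^{-1}:L^q\to L^p$ is the Green operator of the self-adjoint elliptic
operator $L$ on the sphere. The middle term equals $\<\Pi(h)\cdot\xi,\xi\>$, where
$$
\Pi(h)=\frac{n^{n-1}}2\int(1+|y|^2)^{-n}\,(1+y)\cdot\Omega(h)\cdot(1-y)\,dy .
$$
For a $3$-form $\Omega$ the element $\Omega-y\Omega y$ is a $3$-form, and
$y\Omega-\Omega y=2y\wedge\Omega$. Thus $\Pi$ is an $\mathrm O(n)$-equivariant
quadratic map with values in $\Lambda^3\mR^n\oplus\Lambda^4\mR^n$. We shall often
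use the following fact:
\begin{equation}\label{reflect}
\parbox{0.8\textwidth}{a $j$-form which is invariant under the reflections along
$n-j+1$ orthonormal vectors is zero.}
\end{equation}

Let $\dot W(h)$ be the derivative at $s=0$ of the Weyl tensor of $\delta_{1+sh}$.
For an algebraic Weyl tensor $W$, let $h_W$ be the multiple of
$\sum W_{ikjl}y_ky_l$ with $\dot W(h_W)=W$. It is trace-free and divergence-free,
and $h_W(y)y=0$. Hence $\cR(h_W)=0$. It is also even in $y$, so
$\Pi(W):=\Pi(h_W)$ is a $4$-form. With a constant $c_n>0$ we obtain
\begin{equation}\label{localterm}
\cQ(h_W,\xi)=c_n|W|^2+\<\Pi(W)\cdot\xi,\xi\> .
\end{equation}
We call $W$ \emph{admissible} if Clifford multiplication by $\Pi(W)$ has norm less
than $c_n|W|^2$. The admissible tensors form an open $\mathrm O(n)$-invariant cone,
which contains every $W\neq0$ with $\Pi(W)=0$.

\begin{lemma}\label{lem.positive}
Let $h$ be diagonal, trace-free and even in each of $y_2,\dots,y_n$, and assume
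\eqref{growth}. Then $\cQ(h,\xi)\geq0$ for all $\xi$, and equality implies
$\dot W(h)\equiv0$.
\end{lemma}

\begin{proof}
Suppose first that $h$ has compact support. By conformal invariance we may work
on the round sphere $(S^n,g)$. By \eqref{expandI} and \eqref{critical}, the pair
$(1,\Psi)$ is a critical point of $(a,\psi)\mapsto I_{g_a}(\psi)$ in both
variables. For trace-free $h$ the quadratic part of this functional is
$$
\mathcal H(h,\phi)=\int\Big(\frac1{4n}|h|^2|\Psi|^p+\frac12\<\Omega(h)\cdot\Psi,\Psi\>
+\<\cR(h),\phi\>+\frac12\<L\phi,\phi\>\Big).
$$
If $L\phi=-\cR(h)$, then $\mathcal H(h,\phi)=\cQ(h,\xi)$.

Write $h=h^{TT}+h_X$, where $h^{TT}$ is trace-free and divergence-free on $S^n$,
and $h_X$ is the trace-free part of a Lie derivative of $g$
\cite[Lemma~4.57]{besse}. The functional is invariant under diffeomorphisms and
conformal changes. So there is a curve of critical points through $(1,\Psi)$ with
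a tangent vector of the form $(h_X,\phi_X)$, and this vector lies in the null
space of $\mathcal H$. The Killing equation gives $\cR(h^{TT})=0$. Hence
$L\phi_X=-\cR(h)$, and
$$
\cQ(h,\xi)=\mathcal H(h,\phi_X)=\mathcal H(h^{TT},0)
=\frac1{4n}\int|h^{TT}|^2|\Psi|^p+\<\Pi(h^{TT})\cdot\xi,\xi\> .
$$
As the decomposition is unique, $h^{TT}$ is invariant under the reflections along
$e_2,\dots,e_n$. By \eqref{reflect} we have $\Pi(h^{TT})=0$.

In general we apply this to $h_R=\zeta(|y|/R)h$, with a cut-off function $\zeta$.
These fields are diagonal, so $\Omega(h_R)=\Omega(h)=0$. Furthermore
$\cR(h_R)\to\cR(h)$ in $L^q$. Thus
$\cQ(h,\xi)=\lim\frac1{4n}\int|h_R^{TT}|^2|\Psi|^p\geq0$. If the limit is zero,
then $\dot W(h_R)=\dot W(h_R^{TT})$ tends to $0$ as a distribution, so
$\dot W(h)=0$.
\end{proof}

\begin{remark}\label{rem.sign}
The first term of \eqref{localterm} has the opposite sign to Aubin's term in the
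Yamabe problem. The term of \eqref{defQ} from which it comes can be tested on
left-invariant metrics on $S^3$. Let $a_1,a_2,a_3$ be the inverse lengths of the
standard frame, with $a_1a_2a_3=1$. The eigenvalues issuing from $\pm\frac32$ have
absolute values $s=\frac12\sum a_i^{-2}$ and $\sum a_i-s$, see \cite{ks}. Their
mean is $\frac12\sum a_i\geq\frac32$. To second order this is the increase given
by the first term of \eqref{defQ}, while the second term moves the two values
apart.
\end{remark}

\subsection{Expansion of the energy}

In the next proposition the metrics have already been rescaled, so that the
solutions concentrate at unit scale. The fields $h_k$ are allowed to oscillate.

\begin{proposition}\label{prop.expand}
Let $0<\epsilon_k\to0$ and $R_k=\epsilon_k^{-9/20}$. Let $\psi_k$ be solutions for
pairs $(g_k,w_k)$ on $M$, of energy at most $E_n$. Assume the following.
\begin{enumerate}[\rm(A)]
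\item The numbers $\lambda(g_k)$ are bounded away from $0$, and
$\|\kappa\|_\infty\leq\epsilon_k^{6/5}\|\kappa\|_p$ for all
$\kappa\in\ker D^{g_k}$.
\item There are charts with image $B(R_k)$ in which $g_k=(\gamma_k)_{a_k}$, with
$a_k=1+\epsilon_kh_k$ and
\begin{align*}
|\gamma_k-\delta|+Y|\partial\gamma_k|&=o(\epsilon_k)Y^2,&
|h_k|+Y|\dv h_k|&\leq CY^2,\\
|\tr h_k|&=o(1)Y^2,&|\Omega_{a_k}|&\leq C\epsilon_k^2Y^3 .
\end{align*}
Here $\dv$ and $\Omega_{a_k}$ refer to $\gamma_k$. Both $|\psi_k(0)|$ and
$\sup|\psi_k|$ tend to $n^{\frac{n-1}2}$.
\item There are weak limits $h_k\to h$, $\epsilon_k^{-2}\Omega_{a_k}\to\Omega(h)$
and $|h_k|^2\to|h|^2+m$, where $h$ is smooth.
\end{enumerate}
Then there is a unit spinor $\xi$ with
$$
\cQ(h,\xi)+\frac1{4n}\int m|\Psi_\xi|^p\,dy\leq0 .
$$
\end{proposition}

\begin{proof}
We pass to subsequences without comment, and write $\epsilon$, $R$ for
$\epsilon_k$, $R_k$. Note that $\epsilon R^2\to0$ and $R^{1-n}=o(\epsilon^2)$. In
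the chart we identify the spinors of $\delta$ with those of $\gamma_k$, and these
with those of $g_k$, as in Section~\ref{sec.metrics}.

By Lemma~\ref{lem.blowup} we have $\psi_k\to\Psi=\Psi_\xi$ locally uniformly and
$w_k\to1$ weakly. Elements of $\ker L$ are real analytic, so they are determined
by their restrictions to $B(1)$. By Lemma~\ref{lem.kernel} and the inverse
function theorem there are bubbles $\Psi_k\to\Psi$ with
\begin{equation}\label{orth}
\psi_k-\Psi_k\perp\ker L\quad\text{in }L^2(B(1)).
\end{equation}
Let $\Phi_k=\zeta(|y|/R)\Psi_k$, where the cut-off function equals $1$ on $B(R/2)$
and has support in $B(R)$. We regard $\Phi_k$ as a spinor on $M$. The limit $\Psi$
takes up all the energy of $\psi_k$. Therefore
$$
\|\psi_k-\Phi_k\|_p\to0,\qquad\mu_k:=\int(1-w_k)|\Phi_k|^p\,dv^{g_k}\to0 .
$$

\begin{step}
The energy and the error term of $\Phi_k$.
\end{step}
We apply \eqref{expandI} twice. In both cases the region $|y|\geq R/2$ contributes
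$O(R^{1-n})$. In passing from $\delta$ to $\gamma_k$, the linear term vanishes on
$B(R/2)$ by \eqref{critical}, and the other terms are $o(\epsilon^2)Y^{5-2n}$. So
$I_{\gamma_k}(\Phi_k)=E_n/2n+o(\epsilon^2)$. With respect to $\gamma_k$ we have
$T_{\Phi_k}-\frac1n|\Phi_k|^p\gamma_k=o(\epsilon)Y^{3-2n}$ on $B(R/2)$. Hence the
linear term is also negligible in passing from $\gamma_k$ to $g_k$. The other
terms are bounded by $C\epsilon^2Y^{5-2n}$, and (B), (C) give
\begin{equation}\label{testenergy}
I_{g_k}(\Phi_k)=\frac{E_n}{2n}+\epsilon^2\int\Big(\frac{|h|^2+m}{4n}|\Psi|^p
+\frac12\<\Omega(h)\cdot\Psi,\Psi\>\Big)\,dy+o(\epsilon^2).
\end{equation}
In the same way \eqref{Da} gives
\begin{equation}\label{residual}
D^{g_k}\Phi_k-F(\Phi_k)=\epsilon\cR_k+o(\epsilon)\quad\text{in }L^q,
\end{equation}
where $\cR_k$ is supported in $B(R)$, satisfies $|\cR_k|\leq CY^{2-n}$, and tends
weakly to $\cR(h)$. We put $\mathcal E_k=D^{g_k}\Phi_k-w_kF(\Phi_k)$. This differs
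from \eqref{residual} by at most $\mu_k^{1/q}$ in $L^q$.

\begin{step}
The harmonic part of $\psi_k-\Phi_k$ is negligible.
\end{step}
Write $\psi_k=\Phi_k+\phi_k+\kappa_k$, where $\kappa_k$ is the harmonic spinor
closest to $\psi_k-\Phi_k$ in $L^p$. Then
$s_k:=\|\phi_k\|_p+\epsilon+\mu_k^{1/q}$ tends to $0$. The equation for $\psi_k$
implies $\int w_k\<F(\psi_k),\kappa_k\>=0$. We have the pointwise inequality
$\<F(\phi+\kappa)-F(\phi),\kappa\>\geq c|\kappa|^p$, and $\int|\Phi_k|^{p-1}$ is
bounded. With (A) this gives
$$
\|\kappa_k\|_p^p\leq C\int\big(|\Phi_k|^{p-1}+|\phi_k|^{p-1}\big)|\kappa_k|
\leq C\big(\epsilon^{6/5}+\|\phi_k\|_p^{p-1}\big)\|\kappa_k\|_p .
$$
Since $p>2$ and $6q/5>2$, we conclude that
\begin{equation}\label{kappa}
\int\big(|\kappa_k|^p+|\Phi_k|^{p-1}|\kappa_k|\big)=o(s_k^2),\qquad
\|\kappa_k\|_\infty=o(s_k).
\end{equation}
By Young's inequality the integrand in \eqref{kappa} bounds
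$(|\Phi_k|^{p-2}|\kappa_k|)^q$. So $F'(\Phi_k)\kappa_k=o(s_k)$ in $L^q$. As $F'$ is
H\"older continuous with exponent $p-2$, the equation for $\psi_k$ becomes
\begin{equation}\label{linear}
D^{g_k}\phi_k=w_kF'(\Phi_k)\phi_k-\mathcal E_k+o(s_k)\quad\text{in }L^q .
\end{equation}

\begin{step}
We have $s_k\leq C(\epsilon+\mu_k^{1/q})$.
\end{step}
The spinors $\phi_k/s_k$ are bounded in $L^p$. By \eqref{linear} they are also
locally bounded in $W^{1,q}$. So they converge in $L^q_{\rm loc}(\mR^n)$ to some
$\phi\in L^p$. Suppose that $\epsilon+\mu_k^{1/q}=o(s_k)$. Then $L\phi=0$, and
\eqref{orth} and \eqref{kappa} show that $\phi=0$. The $L^n$-norm of $F'(\Phi_k)$
outside a large fixed ball is uniformly small. Hence $F'(\Phi_k)\phi_k=o(s_k)$ in
$L^q(M)$. Now \eqref{linear} and \eqref{distance} give $\|\phi_k\|_p=o(s_k)$, which
contradicts the definition of $s_k$.

\begin{step}
Conclusion.
\end{step}
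The derivative of $I_{g_k,w_k}$ is $\mathcal E_k$ at $\Phi_k$ and $0$ at $\psi_k$.
The trapezoidal rule, together with the H\"older continuity of $F'$, gives
$$
I_{g_k,w_k}(\psi_k)=I_{g_k,w_k}(\Phi_k)+\frac12\int\<\mathcal E_k,\phi_k+\kappa_k\>
+O(\|\phi_k+\kappa_k\|_p^p).
$$
The left hand side is at most $E_n/2n$. By \eqref{kappa} the last term and
$\int\<\mathcal E_k,\kappa_k\>=-\int w_k\<F(\Phi_k),\kappa_k\>$ are $o(s_k^2)$. Thus
\begin{equation}\label{final}
0\geq I_{g_k}(\Phi_k)-\frac{E_n}{2n}+\frac{\mu_k}p+\frac12\int\<\mathcal E_k,\phi_k\>+o(s_k^2).
\end{equation}
Steps 1 and 3 give $\mu_k\leq C(\epsilon^2+\mu_k^{2/q})$. As $q<2$, we get
$\mu_k\leq C\epsilon^2$. Hence $\mu_k^{1/q}=o(\epsilon)$ and $s_k\leq C\epsilon$. As
in Step~3, $\phi_k/\epsilon$ now converges in $L^q_{\rm loc}$ to a spinor
$\phi\in L^p$, and $L\phi=-\cR(h)$. By \eqref{residual} and the bound on $\cR_k$,
$$
\epsilon^{-2}\int\<\mathcal E_k,\phi_k\>\to\int\<\cR(h),\phi\>=-\int\<\cR(h),L^{-1}\cR(h)\> .
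$$
We drop the term $\mu_k/p\geq0$ from \eqref{final}, divide by $\epsilon^2$ and use
\eqref{testenergy}. This proves the proposition.
\end{proof}

\begin{corollary}\label{cor.weyl}
Let $(g_k,w_k)$ tend weakly to $(g,w)$. Let $\psi_k$ be a concentrating sequence
of solutions of energy at most $E_n$, with $x_k\to x$. Suppose that the $g_k$ are
bounded in $C^2$ in a chart about $x$, and that
$\partial^2g_k(x_k+t_ky)-\partial^2g_k(x_k)\to0$ locally uniformly in $y$. Then no
limit point $W$ of the Weyl tensors of $g_k$ at $x_k$ is admissible.
\end{corollary}

\begin{proof}
We make a polynomial change of coordinates of degree $3$, with bounded
coefficients, which brings the $2$-jet of the conformal class at $x_k$ into
conformal normal form. Then $g_k=(1+O(|x|^2))\,\delta_{1+u_k}$, where $u_k$ is
trace-free and bounded in $C^2$. Its second order Taylor polynomial at $0$ is
$h_{W_k}$, with $W_k$ the Weyl tensor at $x_k$.

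Put $\epsilon_k=t_k^2$ and $y=x/t_k$, so that $|x|\leq t_k^{1/10}$ on $B(R_k)$. We
multiply $g_k$ by $t_k^{-2}$, and then by a conformal factor tending uniformly to
$1$. After this (B) holds with $\gamma_k=\delta$ and $h_k(y)=t_k^{-2}u_k(t_ky)$. We
have $h_k\to h_W$ in $C^1_{\rm loc}$, so (C) holds with $m=0$. By
Lemma~\ref{lem.sequence}(i) the rescaled harmonic spinors satisfy
$\|\kappa\|_\infty\leq Ct_k^{5/2}\|\kappa\|_p$, and (A) follows. Hence
$\cQ(h_W,\xi)\leq0$ for some $\xi$. By \eqref{localterm} the tensor $W$ is not
admissible.
\end{proof}

\section{Proof of Theorem \ref{main_exact}}\label{sec.final}

\subsection{Approximation by metrics with admissible Weyl tensor}

Let $V$ be the span of $e_1,e_2,e_3$ in $\mR^n$. From now on
$$
h_*(y)=(y_1^2+y_2^2+y_3^2)\,C_*,\qquad
C_*=\tfrac13\pr_V-\tfrac1{n-3}\pr_{V^\perp},\qquad W_*=\dot W(h_*).
$$
The tensor $W_*$ is invariant under $\mathrm O(3)\times\mathrm O(n-3)$. For a unit
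vector $\nu$ and a symmetric matrix $S$ we put
$W(\nu,S)=\dot W(\frac12\<\nu,y\>^2S)$. Let $\cS_\nu$ be the space of trace-free
symmetric $S$ with $S\nu=0$. Its dimension is $\binom n2-1\geq n+2$. The manifold
of orthonormal pairs in $\cS_\nu$ is therefore $(n-1)$-connected. So fields of
such pairs can always be extended over manifolds of dimension at most $n$.

\begin{lemma}\label{lem.algebra}
Let $(\alpha,S)\in\mR\times\cS_\nu$ be non-zero, and let $W=\alpha W_*+W(\nu,S)$.
\begin{enumerate}[\rm(i)]
\item $W\neq0$.
\item $W$ is admissible if $\alpha=0$, or if $\nu$ lies in a certain neighborhood
of $V\cup V^\perp$.
\item There are orthonormal $A(\nu),B(\nu)\in\cS_\nu$, depending smoothly on
$\nu\in S^{n-1}$, such that $W$ is admissible whenever $S$ lies in their span.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $\odot$ be the Kulkarni--Nomizu product. Up to non-zero factors, $W_*$ is
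the Weyl part of $\pr_V\odot\,C_*$, and $W(\nu,S)$ is
$(\nu\otimes\nu-\frac1{n-2}\delta)\odot S$. The latter determines $S$. Choose
orthonormal vectors $u_1,u_2\in V\cap\nu^\perp$ and $u_3,u_4\in V^\perp\cap\nu^\perp$,
and consider the combination $K_{12}+K_{34}-K_{13}-K_{24}$ of sectional curvatures.
It depends only on the Weyl part of a curvature tensor. It vanishes for
$W(\nu,S)$, and for $\pr_V\odot\,C_*$ it equals $\frac23+\frac2{n-3}$.

(ii) Diagonalizing $S$, we see from \eqref{reflect} that $\Pi(W(\nu,S))=0$.
Likewise $\Pi(W_*)=0$. The mixed term of $\Pi(W)$ is linear in $S$. Let $\nu$ lie
in $V$ or in $V^\perp$, and let $S=v\otimes v$. There are $n-3$ orthonormal vectors
in $V\cup V^\perp$ which are orthogonal to $\nu$ and $v$. By \eqref{reflect} the
mixed term vanishes for such $S$, and hence for all $S$. So $\Pi(W)=0$, and $W$ is
admissible by (i). By compactness of the unit sphere of $\mR\times\cS_\nu$ this
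persists for nearby $\nu$.

(iii) If $\nu\notin V\cup V^\perp$, then $\nu^\perp$ is the orthogonal sum of
$V\cap\nu^\perp$, of $V^\perp\cap\nu^\perp$ and of a line. The trace-free
combinations of the three projections form a trivial plane bundle. For $S$ in
this plane $W$ is invariant under $n-2$ orthogonal reflections, so $\Pi(W)=0$. We
let $A,B$ be an orthonormal frame of this bundle outside the neighborhood in
(ii), and extend the pair arbitrarily over that neighborhood.
\end{proof}

\begin{proposition}\label{prop.admissible}
The sets $X_r$, the coordinates and the metrics $g_r$ of Section~\ref{sec.corr}
can be chosen such that $g_r$ satisfies \eqref{scaled}, and such that for all small
$r$ the Weyl tensor of $g_r$ takes its values in a fixed compact set of admissible
tensors.
\end{proposition}

\begin{proof}
Take a Morse function with critical set $Z$. In a Morse chart it has the form
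$\mathrm{const}+|x|^2Q(x/|x|)$, with a non-degenerate quadratic form $Q$. Replace
$|x|^2$ by a function of $|x|$ with positive derivative, which equals $|x|$ near $0$
and $|x|^2$ near the boundary of the chart. Since $Q$ does not vanish at its
critical points on the unit sphere, the resulting function $f$ satisfies
$$
|df|\geq c,\qquad|\nabla^jf|\leq C_j\dist(\cdot,Z)^{1-j}\quad(j\geq1)
$$
on $M\setminus Z$. Let $\nu=\operatorname{grad}f/|df|$. Fix an orthonormal frame
on a small neighborhood $U'$ of $Z$, and use it to define $A=A(\nu)$ and $B=B(\nu)$
on $U'\setminus Z$. Extend $A$, $B$ to orthonormal sections of the bundle $\cS_\nu$
over $M\setminus Z$. Let $U$ be a neighborhood of $Z$ with $\overline U\subset U'$.

Choose $X_r\supset Z$. At a point of $X_r\cap U$ we use the normal coordinates
given by the fixed frame. At the other points of $X_r$ we use normal coordinates
with $e_1=\nu$. Let $\zeta:M\to[0,1]$ be a cut-off function of $|x|/r$ which is $0$
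on the balls $B(3r)$ and $1$ outside the balls $B(4r)$. For large constants $K$ and
$J$ we set
$$
g_r=g_r'+2K\zeta\,\frac{r^2}{J^2|df|^2}\,S,\qquad S=\cos(Jf/r)A+\sin(Jf/r)B,
$$
where $S$ is regarded as a bilinear form. On the support of $\zeta$ the derivatives
of order $j$ of $\zeta$, $df$, $A$ and $B$ are $O(r^{-j})$. So \eqref{scaled} holds
for $g_r$, with a constant depending on $K$ and $J$. Since
$\delta_{1+h}=\delta-2h+O(|h|^2)$ for trace-free $h$, we have
$$
W^{g_r}=W^{g_r'}+K\zeta\,W(\nu,S)+O(K/J)+o(1)\qquad\text{as }r\to0 .
$$
The tensors $W^{g_r'}$ are bounded independently of $r$ and $K$. Fix $K$ so large
that $W^{g_r'}+KW(\nu,S)$ stays in a compact set of admissible tensors. This is
possible by Lemma~\ref{lem.algebra}(ii), and it takes care of the region $\zeta=1$.

On the balls $B(4r)$ we have $W^{g_r'}=W_*+o(1)$ in the chosen coordinates. For
centers in $U$ we use Lemma~\ref{lem.algebra}(iii). For the other centers
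$\nu=e_1+O(r)$, and we use Lemma~\ref{lem.algebra}(ii). In both cases
$W_*+K\zeta W(\nu,S)$ lies, up to $o(1)$, in a compact set of admissible tensors
which does not depend on $J$. It remains to choose $J$ large.
\end{proof}

\subsection{Proof for the corrugated metrics}

In this section a solution is called \emph{low} if its energy is at most $E_n$.
For each small $\eta>0$ we use Theorem~\ref{main_approx} to choose a $D$-minimal
metric $g$ with
\begin{equation}\label{start}
(1-c\eta^2)^{1-n}\lambda(g)^n>E_n,
\end{equation}
where $c$ is the constant of Lemma~\ref{lem.corr}. We take $g_r$ from
Proposition~\ref{prop.admissible}, and define $g_{r,N}$ and $w_r$ as in
Section~\ref{sec.corr}.

\begin{proof}[Proof of Theorem \ref{main_exact}]
We first let $r$ tend to $0$. After fixing $r$ we let $N$ tend to infinity.
\setcounter{step}{0}

\begin{step}
For small $r$ there is no low solution for $(g_r,w_r)$.
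\end{step}
Suppose there are low solutions for a sequence $r_k\to0$. We may assume that
$w_{r_k}$ converges weakly. By Lemma~\ref{lem.sequence}(ii), \eqref{energybound}
and \eqref{start}, the solutions concentrate. By Lemma~\ref{lem.sequence}(iii) we
may assume that the rescaled weights tend weakly to $1$. But every ball of radius
$11r_k$ contains a ball of radius $r_k$ on which $w_{r_k}\leq1-c\eta^2$. Hence
$t_k/r_k\to0$. By \eqref{scaled} the assumptions of Corollary~\ref{cor.weyl} hold,
and we get a contradiction to Proposition~\ref{prop.admissible}.

For each $\eta$ we fix such an $r\leq\eta$.

\begin{step}
If $\eta$ is small, then for all large $N$ there is no low solution for $g_{r,N}$.
\end{step}
Suppose that, for each $\eta$ in a sequence tending to $0$, there are low solutions
for arbitrarily large $N$. First fix $\eta$. By Step~1 and
Lemma~\ref{lem.sequence}(ii), every sequence of low solutions with $N\to\infty$
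concentrates. Lemma~\ref{lem.sequence}(iii) and Theorem~\ref{thm.ammann} then give
$\lambda(g_{r,N})\geq\lambda_n/2$ for large $N$. Outside the support of $\rho$ we
have $g_{r,N}=g_r$, so by Corollary~\ref{cor.weyl} the maximum points cannot
accumulate there. For large $N$ the maximum point $x^0$ therefore lies in one of
the balls $B(5r/2)$. We work in the coordinates of this ball.

Put $z=x-x^0$, $\chi_0=\chi(x^0)$ and $b=\eta\chi_0^4$. There is a constant
$\Lambda\geq1$, depending on $\eta$ but not on $N$, such that
$$
|\partial^j\rho(x)|\leq\Lambda(\chi_0+|z|)^{4-j}\quad(j=1,2),\qquad
\|\kappa\|_\infty\leq\Lambda\|\kappa\|_p\quad(\kappa\in\ker D^{g_{r,N}}).
$$
For each $\eta$ we now select one low solution, with $N$ so large that its
concentration scale $t$ satisfies
\begin{equation}\label{choice}
\Lambda\big(N^{-1/2}+t^{1/20}\big)\leq\eta .
\end{equation}
In the rest of this step all limits are taken as $\eta\to0$, and $C$ depends only
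on $n$. Set
$$
y=z/t,\qquad\sigma=Nt,\qquad\theta=Nx^0_1,\qquad
\epsilon=t^2+b\min\{1,\sigma^2\},\qquad R=\epsilon^{-9/20}.
$$
Then $\epsilon\to0$ and $tR\leq t^{1/10}$. We check the assumptions of
Proposition~\ref{prop.expand} for $t^{-2}g_{r,N}$. Increasing $N$ if necessary, we
may assume that the region $|y|\leq2R$ lies in $B(3r)$. Assumption (A) follows
from $\Lambda t^{5/2}\leq t^{12/5}\leq\epsilon^{6/5}$.

Let $\ell$ be the first order Taylor polynomial at $x^0$ of $u$ if $\sigma\leq1$,
and of $h_*$ if $\sigma>1$. Then
\begin{equation}\label{split}
u-\ell=t^2h_*(y)+b\min\{1,\sigma^2\}\,G(y_1)+u',
\end{equation}
where
$$
G(y_1)=
\begin{cases}
\sigma^{-2}\big(H(\theta+\sigma y_1)-H(\theta)-\sigma y_1H'(\theta)\big),&\text{if $\sigma\leq1$;}\\
H(\theta+\sigma y_1),&\text{if $\sigma>1$.}
\end{cases}
$$
The remainder $u'$ is $\eta(\rho-\rho(x^0))H(Nx_1)$, minus its first order Taylor
polynomial if $\sigma\leq1$. We have $|G|\leq CY^2$ and $\dv G=0$. We claim that
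\begin{equation}\label{remainder}
|u'|+Y|\dv_yu'|=o(\epsilon)Y^2\qquad\text{for }|y|\leq2R .
\end{equation}
Recall that the divergence does not differentiate $H$. If $\sigma\leq1$, then
$\epsilon=t^2(1+bN^2)$, and Taylor's formula gives
$$
|u'|+|z||\dv_xu'|\leq C\Lambda\eta\big(\chi_0^2+N\chi_0^3+|z|^2\big)|z|^2
\leq C\Lambda\big(N^{-1/2}+|z|^2\big)(1+bN^2)|z|^2 .
$$
If $\sigma>1$, then $\epsilon=t^2+b$. With $d=tY\leq3t^{1/10}$ we get
$$
|u'|+Y|\dv_yu'|\leq C\Lambda\eta(\chi_0^3+d^3)d\leq C\Lambda d^{1/2}(b+d^2).
$$
In both cases \eqref{remainder} follows from \eqref{choice}.

The affine function $\ell$ has value $O(\eta)$ at $x^0$. Its slope with respect to
$y$ is at most $Ctr$ if $\sigma>1$, and at most $Ct(r+bN+\eta\Lambda\chi_0^3)$ if
$\sigma\leq1$. Since $r,b\leq\eta$ and $\Lambda\leq N$, the square of the slope is
$O(\eta\epsilon)$. Let $\gamma=t^{-2}\delta_{1+\ell}$. It follows that in
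$\gamma$-normal coordinates at $x^0$ the metric $\gamma$ satisfies the first
condition in (B). These coordinates can be chosen such that the differential of
the transition to $y$ tends to the identity, uniformly on $B(2R)$. So the
transition affects neither the other bounds in (B) nor weak limits.

We have $t^{-2}g_{r,N}=\gamma_a$, where $a=1+\epsilon\tilde h$ and
$\epsilon\tilde h=(1+\ell)^{-1}(u-\ell)$. Both $\gamma$ and $a$ are diagonal in the
coordinates $y$, and $u-\ell$ is trace-free. By \eqref{diagonal}, \eqref{split} and
\eqref{remainder}, the remaining conditions in (B) hold, with $\Omega_a=0$.

Pass to a subsequence along which $t^2/\epsilon\to\alpha\in[0,1]$,
$\sigma\to\sigma_\infty\in[0,\infty]$ and $\theta\to\theta_\infty$ modulo $2\pi$, and
along which the same case occurs in the definition of $G$. If
$\sigma_\infty=\infty$, then (C) holds with
$$
h=\alpha h_*,\qquad m=(1-\alpha)^2(n-1)/2 .
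$$
If $\sigma_\infty<\infty$, then (C) holds with $m=0$ and
$h=\alpha h_*+(1-\alpha)G_\infty(y_1)$, where
$$
G_\infty''(y_1)=-\max\{1,\sigma_\infty^2\}\,H(\theta_\infty+\sigma_\infty y_1)\neq0 .
$$
In this case $\dot W(h)=\alpha W_*+(1-\alpha)W(e_1,G_\infty'')$, which is non-zero by
Lemma~\ref{lem.algebra}(i). In all cases Lemma~\ref{lem.positive} applies to $h$,
and either $m>0$ or $\dot W(h)\neq0$. Therefore
$\cQ(h,\xi)+\frac1{4n}\int m|\Psi_\xi|^p>0$ for all $\xi$. This contradicts
Proposition~\ref{prop.expand}.

\begin{step}
If $\eta$ is small and $N$ is large, the Weyl tensor of $g_{r,N}$ is admissible at
every point.
\end{step}
Only the balls $B(3r)$ need to be considered. There the Weyl tensor is
$\dot W(u)+O(|u||\partial^2u|+|\partial u|^2)$. As $\rho=\chi^4$, we have
$\eta(N|\partial\rho|+|\partial^2\rho|)=o(1)(1+\eta\rho N^2)$ for fixed $\eta$ and
$N\to\infty$. Hence
$$
\big|W^{g_{r,N}}-W_*+\eta\rho N^2W(e_1,H(Nx_1))\big|\leq(C\eta+o(1))(1+\eta\rho N^2),
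$$
where $C$ depends only on $n$. After dividing by $1+\eta\rho N^2$, the claim
follows from Lemma~\ref{lem.algebra}(ii) and compactness.

\begin{step}
Conclusion.
\end{step}
Fix a $D$-minimal metric $g^*=g_{r,N}$ as in Steps 2 and 3. The metrics in a
$C^2$-neighborhood of $g^*$ are $D$-minimal, and their Weyl tensors are admissible,
hence nowhere zero. Suppose that metrics $g_k\to g^*$ in $C^2$ had low solutions.
By Lemma~\ref{lem.sequence}(ii) and Step~2 these would concentrate, contrary to
Corollary~\ref{cor.weyl} and Step~3. So no metric $g$ near $g^*$ has a low
solution, and $\lambda(g)=\lambda_n$ by Theorem~\ref{thm.ammann}.

Finally let $D^{\tilde g}\psi=\mu\psi$, with $\tilde g\in[g]$ and $\mu,\psi\neq0$.
By \eqref{sobolev} and H\"older's inequality
$$
\lambda_n|\mu|\,\|\psi\|_2^2\leq\mu^2\|\psi\|_q^2\leq\mu^2\|\psi\|_2^2\vol(M,\tilde g)^{1/n}.
$$
If $|\mu|\vol(M,\tilde g)^{1/n}=\lambda_n$, then $|\psi|$ is constant. A multiple of
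$\psi$ is then a solution for $\tilde g$ of energy $E_n$. By conformal invariance
$g$ would have a low solution, which is impossible. Hence
$|\mu|\vol(M,\tilde g)^{1/n}>\lambda_n$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ammann03}
B.~Ammann, \emph{A spin-conformal lower bound of the first positive Dirac
eigenvalue}, Differential Geom. Appl. \textbf{18} (2003), 21--32.

\bibitem{ammann09}
B.~Ammann, \emph{The smallest Dirac eigenvalue in a spin-conformal class and cmc
immersions}, Comm. Anal. Geom. \textbf{17} (2009), 429--479.

\bibitem{adhh}
B.~Ammann, M.~Dahl, A.~Hermann, and E.~Humbert, \emph{Mass endomorphism, surgery
and perturbations}, Ann. Inst. Fourier \textbf{64} (2014), 467--487.

\bibitem{adh}
B.~Ammann, M.~Dahl, and E.~Humbert, \emph{Surgery and harmonic spinors}, Adv.
Math. \textbf{220} (2009), 523--539.

\bibitem{adhtau}
B.~Ammann, M.~Dahl, and E.~Humbert, \emph{Surgery and the spinorial
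$\tau$-invariant}, Comm. Partial Differential Equations \textbf{34} (2009),
1147--1179.

\bibitem{aghm}
B.~Ammann, J.-F. Grosjean, E.~Humbert, and B.~Morel, \emph{A spinorial analogue
of Aubin's inequality}, Math. Z. \textbf{260} (2008), 127--151.

\bibitem{ah}
B.~Ammann and E.~Humbert, \emph{The spinorial $\tau$-invariant and
$0$-dimensional surgery}, J. Reine Angew. Math. \textbf{624} (2008), 27--50.

\bibitem{ahm}
B.~Ammann, E.~Humbert, and B.~Morel, \emph{Mass endomorphism and spinorial Yamabe
type problems on conformally flat manifolds}, Comm. Anal. Geom. \textbf{14}
(2006), 163--182.

\bibitem{aubin}
T.~Aubin, \emph{\'Equations diff\'erentielles non lin\'eaires et probl\`eme de
Yamabe concernant la courbure scalaire}, J. Math. Pures Appl. \textbf{55} (1976),
269--296.

\bibitem{besse}
A.~L. Besse, \emph{Einstein manifolds}, Springer-Verlag, Berlin, 1987.

\bibitem{bmw}
W.~Borrelli, A.~Malchiodi, and R.~Wu, \emph{Ground state Dirac bubbles and
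Killing spinors}, Comm. Math. Phys. \textbf{383} (2021), 1151--1180.

\bibitem{bg}
J.-P. Bourguignon and P.~Gauduchon, \emph{Spineurs, op\'erateurs de Dirac et
variations de m\'etriques}, Comm. Math. Phys. \textbf{144} (1992), 581--599.

\bibitem{brendle}
S.~Brendle, \emph{Blow-up phenomena for the Yamabe equation}, J. Amer. Math. Soc.
\textbf{21} (2008), 951--979.

\bibitem{gromov}
M.~Gromov, \emph{Partial differential relations}, Springer-Verlag, Berlin, 1986.

\bibitem{hijazi}
O.~Hijazi, \emph{A conformal lower bound for the smallest eigenvalue of the Dirac
operator and Killing spinors}, Comm. Math. Phys. \textbf{104} (1986), 151--162.

\bibitem{isobe}
T.~Isobe, \emph{A perturbation method for spinorial Yamabe type equations on
$S^m$ and its application}, Math. Ann. \textbf{355} (2013), 1255--1299.

\bibitem{isx}
T.~Isobe, Y.~Sire, and T.~Xu, \emph{Solutions of spinorial Yamabe-type problems
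on $S^m$: perturbations and applications}, Trans. Amer. Math. Soc. \textbf{376}
(2023), 6397--6446.

\bibitem{ks}
J.~Kling and D.~Schueth, \emph{On the Dirac spectrum of homogeneous $3$-spheres},
J. Geom. Anal. \textbf{32} (2022).

\bibitem{lott}
J.~Lott, \emph{Eigenvalue bounds for the Dirac operator}, Pacific J. Math.
\textbf{125} (1986), 117--126.

\bibitem{nash}
J.~Nash, \emph{$C^1$ isometric imbeddings}, Ann. of Math. (2) \textbf{60} (1954),
383--396.

\bibitem{schoen}
R.~Schoen, \emph{Conformal deformation of a Riemannian metric to constant scalar
curvature}, J. Differential Geom. \textbf{20} (1984), 479--495.

\bibitem{serre}
D.~Serre, \emph{Divergence-free positive symmetric tensors and fluid dynamics},
Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{35} (2018), 1209--1234.

\bibitem{sirexu}
Y.~Sire and T.~Xu, \emph{On the B\"ar--Hijazi--Lott invariant for the Dirac
operator and a spinorial proof of the Yamabe problem}, preprint, 2021.

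\bibitem{weixu}
J.~Wei and T.~Xu, \emph{Noncompactness and a sharp dimension threshold for the
spinorial Yamabe equation}, preprint, 2026, arXiv:2611.38828.

\end{thebibliography}

\end{document}
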